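# Antipodal paths in edge-coloured cubes: two changes for two colours, unboundedly many for three

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every red–blue colouring of the edges of the hypercube $Q_n$ contains a path between antipodal vertices that changes colour at most twice. The best previous bound was $O(\sqrt n)$, and the value conjectured by Feder and Subi is $1$. We also construct 3-colourings in which every antipodal path changes colour at least $(1-o(1))\sqrt{\log n/\log\log n}$ times. This answers a question of Ivan and Johnson, and gives a negative answer to a question of Hollom for every number of colours $q\ge3$. Thus the number of changes is bounded independently of the dimension exactly when there are at most two colours. The upper bound comes from a parity count of Radon partitions.

## 1. Introduction

The cube $Q_n$ has vertex set $\{0,1\}^n$, and $\bar x$ denotes the antipode of $x$. An *antipodal path* is a path from some $x$ to $\bar x$. Let $f_q(n)$ be the least $k$ such that every colouring of $E(Q_n)$ with at most $q$ colours has an antipodal path with at most $k$ colour changes.

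Deleting terms from a sequence of colours never increases its number of changes. We may therefore use walks in place of paths.

### Previous results

Feder and Subi [5] conjectured that $f_2(n)\le1$, and proved $f_2(n)\le n/2$. Leader and Long [9] obtained the same bound with geodesics and asked whether $f_2(n)=o(n)$. The bound was subsequently improved to

- $(3/8+o(1))n$ by Dvořák [3];
- $(5/16+o(1))n$ by Kirchweger, Peitl, Subercaseaux and Szeider [8];
- $(\pi/2+o(1))\sqrt n$ by Hollom [7].

These three results also produce geodesics. Hollom uses a uniformly random starting vertex, and shows that the order $\sqrt n$ cannot be improved in that setting.

Wu and Yang [11] recently proved Norine's conjecture: if antipodal edges always have opposite colours, then there is a monochromatic antipodal path. Djaljapayan [2] gave a shorter proof. Both proofs rely on the symmetry of the colouring, and both papers record Hollom's bound as the latest for arbitrary colourings.

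For more colours, Ivan and Johnson [1, §8] asked whether there is a fixed $q$ for which the least number of changes on an antipodal path, or geodesic, is unbounded as $n$ grows. In the opposite direction, Hollom [7] asked whether every $q$-colouring has an antipodal geodesic with at most $q-1$ changes.

### New results

**Theorem 1.** *For every $n$, we have $f_2(n)\le 2$.*

**Theorem 2.** *If $k\ge1$ and $n\ge(4k+4)^{(k+1)(2k+1)+1}$, then $f_3(n)\ge k$. Consequently*
$$f_3(n)\ge(1-o(1))\sqrt{\frac{\log n}{\log\log n}}.$$
*Moreover, $f_3(9)\ge3$.*

Since $f_q\ge f_3$ for $q\ge3$, we obtain a complete answer to the boundedness problem.

**Corollary 3.** *The function $f_q(n)$ is bounded in $n$ if and only if $q\le2$.*

So the question of Ivan and Johnson has a positive answer, for paths and hence for geodesics. For paths, three is the least number of colours for which this happens. Hollom's question has a negative answer for every $q\ge3$.

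We do not prove the Feder–Subi conjecture itself. Theorem 1 falls short of it by one change, and our paths need not be geodesics.

Theorem 1 follows from a more precise statement. A *red component* is a connected component of the spanning subgraph of red edges, with isolated vertices counting as components. Blue components are defined in the same way. Paths may have length zero.

**Theorem 4.** *For every red–blue colouring of $E(Q_n)$ there are a vertex $x$, a red component $\rho$, and a blue component $\beta$ meeting $\rho$, together with*

- *blue paths from $x$ to $\rho$ and from $\bar x$ to $\rho$, and*
- *red paths from $x$ to $\beta$ and from $\bar x$ to $\beta$,*

*such that these four paths have total length at most $n$.*

In particular, the same pair $x,\bar x$ is joined both by a blue–red–blue walk through $\rho$ and by a red–blue–red walk through $\beta$.

### Method and credit

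Frick and Wellner [6] interpret Fan's lemma [4] as a statement about Radon partitions. One places the labels at points of Euclidean space. The Borsuk–Ulam theorem then forces an odd number of pairs of label sets whose convex hulls intersect. Fan's alternating patterns arise from points on the moment curve.

We run a similar parity count on pairs of cube faces, one with top vertex $x$ and the other with top vertex $\bar x$. If the two label sets were always disjoint, the number of Radon pairs would be odd in every dimension. In the top dimension it is even by symmetry. So the two sets share a label, and this gives the path.

Labelling vertices by monochromatic components, and working with mod 2 sums of monotone paths, are ideas of Wu and Yang [11]. Parities of intersection counts also appear in [2]. Those proofs read the labels of a vertex and of its antipode along a single path, which is where the symmetry of the colouring is needed. We separate the two using the cubical Alexander–Whitney (Serre) diagonal.

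The proof of Theorem 2 is an independent, elementary construction.

## 2. A parity lemma for Radon pairs

Throughout, $n\ge1$ and all chain complexes are over $\mathbb F_2$. A basis element *occurs* in a chain if its coefficient is $1$.

Order $\{0,1\}^n$ coordinatewise. The faces of the solid cube are the intervals $[u,v]$ with $u\le v$. Let $C(Q_n)$ be its cellular chain complex, in which the boundary of a face is the sum of its facets. The antipodal map induces the chain map
$$\tau[u,v]=[\bar v,\bar u].$$

For a finite set $L$, let $C(L)$ be the chain complex of the full simplex on $L$. Its basis consists of the nonempty sets $U\subseteq L$, with $U$ in degree $|U|-1$. On $C(L)\otimes C(L)$ we use the differential $\partial\otimes1+1\otimes\partial$ and the involution $s(U\otimes U')=U'\otimes U$.

**Lemma 5.** *Let $\Psi\colon C(Q_n)\to C(L)\otimes C(L)$ be a chain map that sends each vertex to a single basis element and satisfies $\Psi\tau=s\Psi$. Then, for some face $F$, a term $U\otimes U'$ with $U\cap U'\neq\varnothing$ occurs in $\Psi(F)$.*

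*Proof.* Suppose not. Then $\Psi$ takes values in the $s$-invariant subcomplex $D$ spanned by the terms $U\otimes U'$ with $U\cap U'=\varnothing$.

Order $L$ linearly. A basis element $U\otimes U'$ of $D_d$ determines a word of length $d+2$: list $U\cup U'$ in increasing order, writing $+$ for elements of $U$ and $-$ for elements of $U'$. Define a linear functional $\lambda_d\colon D_d\to\mathbb F_2$ to be $1$ on the basis elements whose word is $+-+-\cdots$, and $0$ on the others.

For a basis element $z$, we then have $\lambda_d(z+sz)=1$ exactly when its word alternates. Geometrically, this says that $(U,U')$ is a Radon partition when $L$ is placed along the moment curve in $\mathbb R^d$.

We claim that
$$\lambda_{d-1}(\partial z)=\lambda_d(z+sz)\qquad(z\in D_d,\ d\ge1).\tag{1}$$
For a basis element $z$, the left side counts the one-letter deletions from its word that leave $+-+\cdots$. Deleting the only $+$ or the only $-$ does not give a term of $\partial z$, but it does not leave an alternating word either.

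If the word alternates, exactly one deletion works: the last letter if the word starts with $+$, and the first letter otherwise. If it does not alternate, fix two equal adjacent letters. A successful deletion must remove one of them, and the two choices leave the same word. So the count is $0$ or $2$. This proves (1).

Next choose chains $c_d\in C_d(Q_n)$ for $0\le d\le n$, with $c_0$ a vertex and
$$\partial c_d=(1+\tau)c_{d-1}\qquad(1\le d\le n).$$
For $c_1$, take a path from $c_0$ to $\tau c_0$. For $d\ge2$, the chain $(1+\tau)c_{d-1}$ is a cycle because $(1+\tau)^2=0$. It is therefore a boundary, since the solid cube is acyclic.

Let $\nu_d=\lambda_d\big((1+s)\Psi c_d\big)$ be the parity of the number of Radon pairs in $\Psi c_d$. Since $\Psi c_0$ is a single pair of distinct labels, $\nu_0=1$. By (1),
$$\nu_d=\lambda_{d-1}(\partial\Psi c_d)=\lambda_{d-1}\big(\Psi(1+\tau)c_{d-1}\big)=\nu_{d-1}.$$
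Hence $\nu_n=1$.

But the cube has only one $n$-dimensional face, so $\tau c_n=c_n$. Then $(1+s)\Psi c_n=0$ and $\nu_n=0$, a contradiction. ∎

## 3. Two colours

### 3.1 Three standard chain maps

**The diagonal.** Define $\Delta\colon C(Q_n)\to C(Q_n)\otimes C(Q_n)$ by
$$\Delta[u,v]=\sum_{u\le x\le v}[u,x]\otimes[x,v].$$
For $n=1$, with vertices $v_0,v_1$ and edge $e$, we have
$$\partial\Delta e=\partial(v_0\otimes e+e\otimes v_1)=v_0\otimes v_0+v_1\otimes v_1=\Delta\partial e.$$
For general $n$, the map $\Delta$ is the $n$-th tensor power of this map, with the factors rearranged. So it is a chain map.

The other two maps come from the staircase triangulation. Let $P=S_1\times\dots\times S_m$ be a product of nonempty finite linear orders, and let $[P]$ be the sum of its maximal chains, regarded as simplices. A *facet* of $P$ is obtained by deleting one value from one factor of size at least two. Then
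$$\partial[P]=\sum_{P'\text{ a facet of }P}[P'].\tag{2}$$
To see this, delete one element from a maximal chain. If the remaining chain misses a value of some factor, it is a maximal chain of the corresponding facet, and every such chain has exactly one completion in $P$. Otherwise it has one diagonal step and exactly two completions, so it cancels.

**Labellings.** A *monotone path* in $Q_n$ is a path in which every step changes a $0$ to a $1$. For any map $\ell\colon\{0,1\}^n\to L$, put
$$\ell_\#[u,v]=\sum\{\ell(x_0),\dots,\ell(x_d)\},$$
where the sum is over the monotone paths $u=x_0,\dots,x_d=v$ whose labels are pairwise distinct. This is the triangulation $F\mapsto[F]$ followed by the simplicial map induced by $\ell$. By (2), it is a chain map $C(Q_n)\to C(L)$.

**Products.** For linearly ordered finite sets $\mathcal R$ and $\mathcal B$, put
$$\kappa\colon C(\mathcal R)\otimes C(\mathcal B)\to C(\mathcal R\times\mathcal B),\qquad \kappa(S\otimes T)=[S\times T].$$
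This is the Eilenberg–Zilber map, and it is a chain map by (2). Every set occurring in $\kappa(S\otimes T)$ is a subset of $S\times T$.

### 3.2 The chain map of a colouring

Fix a red–blue colouring of $E(Q_n)$. Let $\mathcal R$ and $\mathcal B$ be the sets of red and blue components, ordered arbitrarily. Write $r(x)$ and $b(x)$ for the red and blue components containing $x$.

An edge along which $r$ changes is blue, and an edge along which $b$ changes is red. In particular,
$$\text{the labels }(r,b)\text{ of adjacent vertices agree in at least one entry.}\tag{3}$$

Define the chain map
$$\Phi=(r_\#\otimes b_\#)\,\Delta\colon\ C(Q_n)\to C(\mathcal R)\otimes C(\mathcal B).$$

**Lemma 6.** *Suppose that $S\otimes T$ occurs in $\Phi[u,x]$, and let $\rho\in S$ and $\beta\in T$. Then:*

1. *$\rho$ and $\beta$ have a common vertex;*
2. *there is a blue monotone path of length at most $|S|-1$ from a vertex of $\rho$ to $x$;*
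3. *there is a red monotone path of length at most $|T|-1$ from a vertex of $\beta$ to $x$.*

*Proof.* Put $k=|S|-1$ and $l=|T|-1$, so that $\dim[u,x]=k+l$. The coefficient of $S\otimes T$ is the parity of the number of monotone paths $u=x_0,\dots,x_{k+l}=x$ with
$$\{r(x_0),\dots,r(x_k)\}=S,\qquad\{b(x_k),\dots,b(x_{k+l})\}=T.$$
This number is odd. Hence there are orderings $\rho_0,\dots,\rho_k$ of $S$ and $\beta_0,\dots,\beta_l$ of $T$ for which an odd number of these paths satisfy $r(x_i)=\rho_i$ and $b(x_{k+j})=\beta_j$ for all $i,j$.

Let $w$ be a lattice path from $(0,0)$ to $(k,l)$ with steps $(1,0)$ and $(0,1)$. Let $\mathcal P(w)$ be the set of monotone paths from $u$ to $x$ whose successive labels are $(\rho_i,\beta_j)$, as $(i,j)$ runs along $w$. By (3), the paths counted above are exactly those in $\mathcal P(w_0)$, where $w_0$ is the lattice path through $(k,0)$. So $|\mathcal P(w_0)|$ is odd.

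We claim that $|\mathcal P(w)|$ is odd for every $w$. Suppose that $w$ and $w'$ differ only at position $m$, where they pass from $(i,j)$ to $(i+1,j+1)$ through $(i+1,j)$ and $(i,j+1)$ respectively. Given a path in $\mathcal P(w)\sqcup\mathcal P(w')$, replace $x_m$ by the other common neighbour $y$ of $x_{m-1}$ and $x_{m+1}$.

By (3), the label of $y$ shares an entry with each of $(\rho_i,\beta_j)$ and $(\rho_{i+1},\beta_{j+1})$. These two pairs differ in both entries. So the label of $y$ is $(\rho_{i+1},\beta_j)$ or $(\rho_i,\beta_{j+1})$.

The replacement is therefore a fixed-point-free involution of $\mathcal P(w)\sqcup\mathcal P(w')$, and $|\mathcal P(w)|\equiv|\mathcal P(w')|\pmod 2$. Any two lattice paths are connected by such moves, which proves the claim.

In particular, every $\mathcal P(w)$ is nonempty.

- A lattice path through $(i,j)$ gives a vertex in $\rho_i\cap\beta_j$. This proves the first assertion.
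- The lattice path through $(0,l)$ gives a monotone path to $x$ whose final $k$ edges form a blue path meeting every $\rho_i$. This proves the second.
- The lattice path through $(k,0)$ proves the third in the same way. ∎

### 3.3 Proof of Theorems 4 and 1

Put $L=\mathcal R\times\mathcal B$ and define
$$\Psi=(\kappa\Phi\otimes\kappa\Phi)(1\otimes\tau)\Delta\colon\ C(Q_n)\to C(L)\otimes C(L).$$
This is a composition of chain maps. Explicitly,
$$\Psi[u,v]=\sum_{u\le x\le v}\kappa\Phi[u,x]\otimes\kappa\Phi[\bar v,\bar x].\tag{4}$$
It sends a vertex $x$ to the basis element $\{(r(x),b(x))\}\otimes\{(r(\bar x),b(\bar x))\}$. Since $x\mapsto\bar x$ is a bijection from $[u,v]$ to $[\bar v,\bar u]$, we also have
$$\Psi\tau[u,v]=\sum_{u\le x\le v}\kappa\Phi[\bar v,\bar x]\otimes\kappa\Phi[u,x]=s\Psi[u,v].$$

By Lemma 5, some $\Psi[u,v]$ contains a term $U\otimes U'$ in which $U$ and $U'$ share a label $(\rho,\beta)$. By (4), there are a vertex $x\in[u,v]$, a term $S\otimes T$ occurring in $\Phi[u,x]$, and a term $S'\otimes T'$ occurring in $\Phi[\bar v,\bar x]$, such that $U\subseteq S\times T$ and $U'\subseteq S'\times T'$. Hence
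$$\rho\in S\cap S',\qquad\beta\in T\cap T'.$$

Apply Lemma 6 to both terms. It shows that $\rho$ meets $\beta$. It also gives blue paths joining $x$ and $\bar x$ to $\rho$, and red paths joining $x$ and $\bar x$ to $\beta$. Their total length is at most
$$(|S|+|T|-2)+(|S'|+|T'|-2)=\dim[u,x]+\dim[\bar v,\bar x]=\dim[u,v]\le n.$$
This proves Theorem 4.

Joining the ends of the two blue paths by a red path inside $\rho$ gives a walk from $x$ to $\bar x$ with at most two changes. This proves Theorem 1. ∎

## 4. Three colours

A *run* of a path is a maximal monochromatic segment with at least one edge.

The function $f_3$ is nondecreasing. Indeed, give two opposite facets of $Q_{n+1}$ the same colouring of $Q_n$, and colour the remaining edges arbitrarily. An antipodal path then projects to an antipodal walk in $Q_n$ with no more changes.

### 4.1 A colouring of $Q_9$

Use the colours $\gamma\in\mathbb Z/3$, and name the nine coordinates $z_\gamma,p_\gamma,p'_\gamma$. Colour the edges as follows.

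- Edges in direction $z_\gamma$ have colour $\gamma$.
- Where $z_\gamma=0$, edges in directions $p_\gamma$ and $p'_\gamma$ have colours $\gamma+1$ and $\gamma+2$ respectively.
- Where $z_\gamma=1$, these two colours are exchanged.

Suppose an antipodal path has at most two changes. It uses all three directions $z_\gamma$, so it has exactly three runs, of distinct colours $\alpha,\gamma,\delta$ in that order. The coordinate $z_\gamma$ is constant on the first run, and constant with the opposite value on the last.

One of the directions $p_\gamma,p'_\gamma$ therefore has colour $\delta$ at all vertices of the first run and colour $\alpha$ at all vertices of the last. It never has colour $\gamma$. So the path never uses this direction, a contradiction. Hence $f_3(9)\ge3$.

### 4.2 The general construction

Fix $k\ge1$ and put $K=2k+1$. For $1\le i\le K$, let $\gamma_i\in\{1,2,3\}$ be congruent to $i$ modulo $3$.

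Call a sequence of paths $P_0,P_1,\dots,P_{K+1}$ a *scheduled walk* if:

- $P_0$ and $P_{K+1}$ are single vertices, antipodal to each other;
- for $1\le i\le K$, all edges of $P_i$ have colour $\gamma_i$, where $P_i$ may have no edges;
- $P_i$ and $P_{i+1}$ share a vertex for every $0\le i\le K$.

An antipodal path with at most $k$ runs gives a scheduled walk. Its first run can be assigned an index at most $3$, and each later run an index one or two larger than the previous one. The remaining indices are filled with single vertices.

It therefore suffices to construct a colouring with no scheduled walk. Every antipodal path then has at least $k+1$ runs, and so at least $k$ changes.

**The coordinates.** We construct a finite rooted tree whose nodes will be the coordinates of the cube. Each node $t$ carries a graph $G_t$ on $\{0,\dots,K+1\}$ that contains all the edges $\{i,i+1\}$. At the root, $G_t$ is complete.

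Given $t$, fix a shortest path $I_t$ from $0$ to $K+1$ in $G_t$. For every *ordered* pair $(i,j)$ such that $\{i,j\}$ is an edge of $I_t$ and $|i-j|\ge2$, give $t$ a child $t(i,j)$. The graph of this child is $G_t$ with the edge $\{i,j\}$ deleted.

Each node has at most $2(K+1)=4k+4$ children. The depth is at most the number of deletable edges, which is $\binom{K+1}2=(k+1)(2k+1)$. So the number $N$ of nodes satisfies
$$N\le(4k+4)^{(k+1)(2k+1)+1}.\tag{5}$$

**Subcubes.** Write the vertices of $Q_N$ as $y=(y_t)$, indexed by the nodes. For each node $t$ we define subcubes $X^t_0,\dots,X^t_{K+1}$. At the root, they all equal $Q_N$. For a child $t'=t(i,j)$, put
$$X^{t'}_i=X^t_i\cap\{y_t=0\},\qquad X^{t'}_j=X^t_j\cap\{y_t=1\},$$
and put $X^{t'}_h=X^t_h$ for $h\ne i,j$. Two properties follow by induction.

(a) Membership in $X^t_i$ depends only on the coordinates indexed by proper ancestors of $t$.

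(b) If $i\neq j$ are nonadjacent in $G_t$, then $X^t_i\cap X^t_j=\varnothing$.

**The colouring.** A shortest path is induced, so no three vertices of $I_t$ are pairwise adjacent in $G_t$. By (b), each $y$ lies in $X^t_i$ for at most two vertices $i$ of $I_t$.

Give the edge at $y$ in direction $t$ the least colour outside the set
$$\{\gamma_i:\ i\in V(I_t),\ 1\le i\le K,\ y\in X^t_i\}.$$
Such a colour exists because there are three colours. By (a), both endpoints of the edge prescribe the same colour.

**There is no scheduled walk.** Suppose that $P_0,\dots,P_{K+1}$ is one. Call a node $t$ *consistent* if $V(P_i)\subseteq X^t_i$ for every $i$. The root is consistent. We show that every consistent node has a consistent child, which is impossible in a finite tree.

Let $t$ be consistent and let $i\in V(I_t)$. Then $P_i$ has no edge in direction $t$. This is clear for $i=0$ and $i=K+1$. For the other $i$, it holds because no edge in direction $t$ at a vertex of $X^t_i$ has colour $\gamma_i$. Hence $y_t$ is constant on $P_i$ for every $i\in V(I_t)$.

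These constants differ at the two ends of $I_t$, since $P_0$ and $P_{K+1}$ are antipodal. So $I_t$ has an edge $\{i,j\}$ with $y_t=0$ on $P_i$ and $y_t=1$ on $P_j$. The paths $P_i$ and $P_j$ are then disjoint, which forces $|i-j|\ge2$. Thus the child $t(i,j)$ exists, and it is consistent.

This contradiction shows that $f_3(N)\ge k$. By (5) and monotonicity, the first assertion of Theorem 2 follows.

Finally, fix $0<\varepsilon<1$ and take $k=\lfloor(1-\varepsilon)\sqrt{\log n/\log\log n}\rfloor$. The logarithm of the right side of (5) is $\big((1-\varepsilon)^2+o(1)\big)\log n$, which is less than $\log n$ for large $n$. This gives the asymptotic bound and completes the proof of Theorem 2. ∎

## 5. Further consequences and remaining problems

Feder and Subi [5] showed that every red–blue colouring has a monochromatic path whose ends are at distance at least $\lceil n/2\rceil$. Theorem 4 gives an analogue for one change.

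**Corollary 7.** *Every red–blue colouring of $E(Q_n)$ has a path with at most one colour change whose ends are at Hamming distance at least $\lceil3n/4\rceil$.*

*Proof.* One of the four paths in Theorem 4 has length at most $\lfloor n/4\rfloor$. It is an end segment of the blue–red–blue walk or of the red–blue–red walk from $x$ to $\bar x$. Delete it from that walk. ∎

Improving $3n/4$ to $n-o(n)$ here is equivalent to the Feder–Subi conjecture. Indeed, given a counterexample on $Q_m$, colour each factor of $Q_{hm}=(Q_m)^h$ by it. A one-change path projects to a walk with at most one change in each factor. Its ends are therefore at distance at most $h(m-1)$.

Soltész [10] asked whether the Feder–Subi conjecture holds with the antipodal map replaced by any automorphism. Our bound extends to all involutions.

**Corollary 8.** *Let $\varphi$ be an automorphism of $Q_n$ of order two. In every red–blue colouring, some $x$ is joined to $\varphi(x)$ by a path with at most two changes.*

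*Proof.* Write $\varphi(x)_i=x_{\pi(i)}+a_i\pmod 2$, where $\pi^2=\mathrm{id}$ and $a_{\pi(i)}=a_i$. Pass to an invariant subcube by fixing every coordinate with $\pi(i)=i$ and $a_i=0$. Then complement one coordinate in each transposed pair with $a_i=0$.

In the new coordinates, all $a_i$ equal $1$, so $\varphi$ reverses the coordinatewise order. Sections 2 and 3 use only that $x\mapsto\bar x$ is an order-reversing involution of the cube. They therefore apply with $\varphi(x)$ in place of $\bar x$. ∎

Three problems remain open: whether $\sup_n f_2(n)$ is $1$ or $2$, whether a constant bound holds for geodesics with two colours, and what the true growth rate of $f_3(n)$ is.
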